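\documentclass{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bnd}{\partial}
\newcommand{\Ghat}{\widehat{G}}
\newcommand{\Find}{\textsc{Find}}
\newcommand{\Test}{\textsc{Test}}
\DeclareMathOperator{\polylog}{polylog}

\title{Almost-optimal decremental reachability in minor-free digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Karczmarz and Zheng [SODA '25] used VC set systems to build a decremental reachability oracle for $K_h$-minor-free digraphs with total update time $\Ot(n^{2-1/h})$. We solve the problem in almost-linear time for every fixed $h$.
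\begin{itemize}
\item We give a Las Vegas data structure that processes any online sequence of edge deletions and $q$ arbitrary-pair reachability queries in expected time $n^{1+o(1)}+q\polylog n$. Neither exponent depends on $h$.
\item We prove a structural theorem about reachable sets in plane digraphs with vortices, valid across different versions of a decremental graph. Among sufficiently many such sets, the later ones cannot all gain over the earlier ones on many common stretches of a face.
\item We show that any sequence of sets with this property is almost contiguous, in the amortized sense, in a list that moves each accessed set to its front. This takes the place of the Sauer--Shelah lemma and removes $h$ from the exponent.
\end{itemize}
\end{abstract}

\section{Introduction}

A \emph{decremental reachability oracle} stores a digraph while its edges are deleted, and tells on request whether a vertex $u$ can currently reach a vertex $v$. If the source $u$ is fixed, or if we only ask about strong connectivity, near-linear total time is possible in all digraphs~\cite{BPW19}. Arbitrary pairs are much harder. With $n$ vertices and $m$ edges, constant query time is known with $O(mn)$ total update time~\cite{RZ08,Lac13}. The OMv conjecture rules out combining near-linear total update time with polylogarithmic query time~\cite{HKNS15}.

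\paragraph{Graph classes.}
This lower bound does not apply to planar or minor-free digraphs. The static planar problem has had a near-optimal solution since the work of Thorup~\cite{Tho04}. Italiano, Karczmarz, \L\k{a}cki and Sankowski~\cite{IKLS17} solved the decremental single-source problem in planar digraphs deterministically in near-linear time. For arbitrary pairs, Karczmarz~\cite{Kar18} obtained the first two rows of Table~\ref{tab}, both with polynomial query time unless the total update time is almost quadratic. The fully dynamic problem, which we do not address, is studied in~\cite{Sub93,DS07} and very recently in~\cite{KW26}.

\paragraph{$K_h$-minor-free digraphs and VC set systems.}
Karczmarz and Zheng~\cite{KZ25} were the first to combine fast queries with subquadratic total update time. They showed that the reachable sets of all versions of the graph form a set system of VC dimension less than $h$, and they kept a separate data structure for each trace of this system on the boundary of a piece. The number of traces is bounded by a polynomial whose degree grows with $h$, so only small pieces are affordable and the saving over quadratic time vanishes as $h$ grows. The same happens in VC-based algorithms for the diameter~\cite{DHV22,KZ25}. There, Kluk, Pilipczuk, Pilipczuk and Stamoulis~\cite{KPPS25} removed the dependence for bounded genus, apices and clique-sums, and identified vortices as the remaining obstacle.

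\begin{table}[ht]
\centering
\begin{tabular}{llll}
\hline
Class & Total update time & Query time & Reference\\
\hline
planar & $\Ot(n^2/t)$, any $t\in[1,n]$ & $\Ot(\sqrt t)$ & \cite{Kar18}\\
$K_h$-minor-free & $\Ot(n^{3/2})$ & $\Ot(\sqrt n)$ & \cite{Kar18}\\
$K_h$-minor-free & $\Ot(n^{2-1/h})$ & $O(1)$ & \cite{KZ25}\\
$K_h$-minor-free & $n^{1+o(1)}$ & $\polylog n$, amortized & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\caption{Decremental arbitrary-pair reachability.}\label{tab}
\end{table}

\subsection{An algorithmic template}

\paragraph{Pieces and rows.}
We decompose the graph recursively into pieces whose squared boundary sizes sum to $\Ot(n)$. As in~\cite{IKLS17,Kar18}, we can then afford to store reachability between the boundary vertices of each piece. The \emph{row} of a vertex $u$ in a piece is the set of boundary vertices that $u$ reaches inside it. A query depends on the rows of $u$ in all pieces containing $u$, and on the analogous sets for $v$. These sets are too large to write down.

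\paragraph{Self-adjusting lists.}
Each piece keeps its boundary in a list. Our goal is that rows consist of few runs in this list, in the spirit of the low-crossing orders used in~\cite{DHV22}. We do not compute a good order. Whenever we happen to meet a row with too many runs, we move its elements to the front of the list. We prove that, for a boundary of size $N$, only $N^{1+o(1)}$ runs are ever moved. We can therefore spend $\Ot(N)$ time on each.

\paragraph{Combining the two.}
A query starts from the assumption that $u$ reaches every boundary vertex. It finds a connection under this assumption and checks it one level lower. A failed check reveals an entire gap between two runs of a row. So either the query ends after few checks, or it has found a row that should be moved to the front.

\subsection{Our contribution}

\begin{theorem}\label{thm:main}
Fix $h$. There is a Las Vegas data structure that, given an $n$-vertex $K_h$-minor-free digraph, processes any online sequence of edge deletions and $q$ reachability queries in expected total time
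\[ n^{1+o(1)}+O(q\log^{16}n), \]
including preprocessing. The operations may depend on the answers to earlier queries.
\end{theorem}

The bound is optimal up to a subpolynomial factor. For $n$ deletions and $n$ queries, Table~\ref{tab} previously gave $\Ot(n^{3/2})$ in minor-free digraphs. Unlike the oracle of~\cite{KZ25}, ours is randomized and its query bound is amortized. The hidden constants are very large, and we have not optimized the exponent $16$. To compute the graph minor decomposition in almost-linear time we use a recent preprint~\cite{HJ26}. It is not needed if the decomposition is given.

\paragraph{Reachable sets in the presence of vortices.}
Let two reachable sets on a face of a plane digraph be taken at different times. The earlier set cannot interleave with the new elements of the later one. A single vortex destroys this property. Theorem~\ref{thm:tame} gives a substitute that survives, which we call \emph{tameness}. Its proof uses directed paths as separators, following Thorup~\cite{Tho04}.

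\paragraph{Lists for tame sequences.}
Theorem~\ref{thm:runs} bounds the number of runs for every tame sequence and does not refer to graphs. The lists are the orders of Durbin's positional Burrows--Wheeler transform~\cite{Dur14}, and the last step of our analysis adapts the run-counting argument of Kempa and Kociumaka~\cite{KK20}. The first step is an entropy argument. It is related to questions about increasing sequences of tuples~\cite{GL21,FSW25} and to samplers for monotone patterns~\cite{BCLW19}. Learning gaps from failed probes is also the idea behind the Minesweeper join algorithm~\cite{NNRR14}.

\subsection{Organization}
Section~\ref{sec:sets} defines tame sequences and states the two theorems about them. Section~\ref{sec:oracle} builds the oracle for near-embedded digraphs, and Section~\ref{sec:minor} extends it to all minor-free digraphs. The two theorems are proved in Sections~\ref{sec:tame} and~\ref{sec:runs}. Appendix~\ref{app} constructs the pieces.

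\subsection{Preliminaries}
Constants may depend on $h$ and on a parameter $\eps\in(0,1]$. Logarithms are binary. Minors, drawings and connectedness refer to the underlying undirected graph.

Let $H_0$ be drawn in a surface, and let $\Delta$ be a closed disc that meets the drawing exactly in vertices $z_1,\dots,z_r$, which lie on $\bnd\Delta$ in this cyclic order. A \emph{vortex of width $w$} on $\Delta$ is a graph that shares exactly $z_1,\dots,z_r$ with $H_0$ and has \emph{bags} $B_1,\dots,B_r$ of at most $w$ vertices. We require that $z_j\in B_j$, that every vertex and edge of the vortex lies in a bag, and that the bags containing any one vertex are cyclically consecutive. A digraph is \emph{near-embedded} if it consists of such a \emph{base} $H_0$ and at most $p$ disjoint vortices on disjoint discs, where $p$, $w$ and the Euler genus of the surface are constants.

\begin{theorem}[\cite{RS03}; algorithm from {\cite[Theorem~2.1]{HJ26}}]\label{thm:gmst}
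Every $K_h$-minor-free graph has a tree decomposition of adhesion $O(1)$ in which each torso becomes near-embedded after deleting $O(1)$ apex vertices. The decomposition and the embeddings have total size $O(n)$ and can be computed in $n^{1+o(1)}$ time.
\end{theorem}

\begin{theorem}[\cite{BPW19}]\label{thm:bpw}
In a digraph of size $m$ under edge deletions, one can test in $O(1)$ time whether two vertices are strongly connected, or whether a vertex is reachable from a fixed source. The expected total update time is $\Ot(m)$.
\end{theorem}

A sequence is \emph{$k$-sparse} if any $k$ consecutive entries are distinct. A \emph{$(k,s)$-formation} is a concatenation of $s$ permutations of the same $k$ symbols. We need only the following weak form of a theorem of Klazar.

\begin{theorem}[\cite{Kla92,Niv10}]\label{thm:klazar}
For fixed $k$ and $s$, a $k$-sparse sequence over $\ell$ symbols that has no $(k,s)$-formation as a subsequence has length $O(\ell\log(\ell+1))$.
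\end{theorem}

\section{Tame sequences of sets}\label{sec:sets}

Let $\Omega$ be a linearly ordered set. The \emph{trace} of $X\subseteq\Omega$ on an interval $I$ is $X\cap I$.

\begin{definition}
A sequence $X_1,\dots,X_m\subseteq\Omega$ is \emph{$\kappa$-tame} if there are no indices $j_1<\dots<j_\kappa$ and $\kappa$ disjoint intervals such that each of the intervals meets $X_{j_b}\setminus X_{j_a}$ for all $a<b$.
\end{definition}

Tameness allows later sets to lose elements anywhere. It also allows them to gain arbitrary elements in a few places. It only forbids repeated gains in many places at once.

Consider a near-embedded digraph in the sphere. We say that it has \emph{targets} $\Omega$ if there is a closed disc $\Delta_0$, disjoint from the vortex discs, that meets the drawing exactly in the vertices of $\Omega$, and each of these has a single incident edge, which is incoming. We order $\Omega$ along $\bnd\Delta_0$.

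\begin{theorem}\label{thm:tame}
For all $p,w$ there is $\kappa$ with the following property. Let $H$ be near-embedded in the sphere, with at most $p$ vortices of width $w$ and with targets $\Omega$. Let $H\supseteq H_1\supseteq H_2\supseteq\cdots$ be spanning subgraphs, let $s_1,s_2,\dots$ be any vertices, and let $X_j$ be the set of targets reachable from $s_j$ in $H_j$. Then $X_1,X_2,\dots$ is $\kappa$-tame.
\end{theorem}

Now let $L$ be a list of the elements of $\Omega$, in an arbitrary order. A \emph{run} of $X$ is a maximal block of consecutive entries of $L$ that belong to $X$. A \emph{gap} of $X$ is a run of its complement. To \emph{promote} $X$ is to move its elements to the front of $L$, keeping their relative order.

\begin{theorem}\label{thm:runs}
Fix $\kappa$ and $\eps$. Let $|\Omega|=N\ge2$ and let $X_1,\dots,X_m$ be $\kappa$-tame. Promote these sets one after another, starting from any list, and count the runs of each just before its promotion. The total is
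$O\big((m+N^{1+\eps})\log^3(m+N)\big)$.
\end{theorem}

The order of $\Omega$ matters only in the analysis. The algorithm never needs to know it.

\section{Decremental reachability in near-embedded digraphs}\label{sec:oracle}

\begin{theorem}\label{thm:near}
For a near-embedded digraph $G$ on $n$ vertices, given with its embedding, any online sequence of deletions and $q$ queries can be processed in expected time $\Ot(n^{1+\eps})+O(q\log^{15}n)$. One algorithm achieves this for all fixed $\eps>0$.
\end{theorem}

We work in a digraph $\Ghat$ obtained by splitting the vertices of $G$ into copies. The copies are joined by \emph{links}, which are edges that come in opposite pairs and are never deleted. A \emph{piece} is a subgraph $P$ of $\Ghat$ in the tree described below. Its \emph{boundary} $\bnd P$ consists of its vertices incident to a link that is not in $P$. Let $U_P$ be the union of the boundaries of the children of $P$, or $V(P)$ if $P$ is a leaf. For $u\in V(P)$, the \emph{out-row} of $u$ in $P$ is the set of vertices of $\bnd P$ that $u$ currently reaches inside $P$. \emph{In-rows} are defined symmetrically.

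\begin{lemma}\label{lem:pieces}
In $\Ot(n)$ time one can construct $\Ghat$, of size $O(n)$, and a rooted tree of $\Ot(n)$ pieces of depth $O(\log n)$, with these properties.
\begin{enumerate}[label=(\alph*),nosep]
\item A deletion in $G$ corresponds to $O(1)$ deletions in $\Ghat$. At all times $u$ reaches $v$ in $G$ if and only if a copy of $u$ reaches a copy of $v$ in $\Ghat$, regardless of which copies we choose.
\item The root is $\Ghat$ and the leaves have size $O(1)$. Every non-leaf piece is the disjoint union of its children together with some links.
\item $\sum_P|U_P|^2=\Ot(n)$.
\item Each $\bnd P$ has an order in which every chronological sequence of out-rows in $P$ is $\kappa$-tame, for a constant $\kappa$. The same holds for in-rows.
\end{enumerate}
\end{lemma}

The proof combines cycle separators with Theorem~\ref{thm:tame} and is given in Appendix~\ref{app}. By (b), $\bnd P\subseteq U_P$, and every vertex of $\Ghat$ lies in exactly one leaf.

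\subsection{Lists and counters}

Put $\lambda=\lceil\log^4n\rceil$. Each piece keeps two lists of its boundary, an \emph{out-list} and an \emph{in-list}. We promote a set in the out-list only if it is a current out-row with more than $\lambda$ runs. We treat the in-list in the same way.

\begin{lemma}\label{lem:promotions}
The sets ever promoted in one list of $P$ have $\Ot(|\bnd P|^{1+\eps})$ runs in total. In particular, this bounds the number of promotions.
\end{lemma}
\begin{proof}
Let $m=\lceil|\bnd P|^{1+\eps}\rceil$. By Lemma~\ref{lem:pieces}(d) and Theorem~\ref{thm:runs}, the first $m$ promoted sets, or all of them if there are fewer, have $O(m\log^3n)$ runs in total. Each has more than $\lambda$ runs. So for large $n$ there are fewer than $m$ promotions.
\end{proof}

We store each list in the leaves of a balanced binary tree, in which a split or a concatenation changes $O(\log n)$ nodes. We identify a node with the set of leaves below it. Consider the $O(|U_P|)$ nodes in the trees of $P$ and of its children. For every pair $\alpha,\beta$ of them, the piece $P$ stores a \emph{counter}: the number of pairs $(x,y)\in\alpha\times\beta$ such that $x$ reaches $y$ in $P$.

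When one pair of $U_P$ loses reachability, $O(\log^2n)$ counters change. When a tree node changes, we recompute its counters by adding those of its two children. Promoting a set with $k$ runs in a list of $P$ takes $O(k)$ splits and concatenations. It therefore costs
\begin{equation}\label{eq:cost}
\Ot\big(k\,(|U_P|+|U_{P'}|)\big),
\end{equation}
where $P'$ is the parent of $P$. Using the counters and the sizes of the nodes, we can list the runs of the in-row of any $b\in\bnd P$ in $O(\log n)$ time per run.

\subsection{Reachability between boundary vertices}

After a deletion we update the pieces that contain the deleted edge, from the leaf upwards. A leaf is recomputed in constant time. A piece is processed only when its children are fully up to date.

\begin{lemma}\label{lem:closure}
Let $P$ be a non-leaf piece and $N=|U_P|$. The reachability relation of $P$ on $U_P$ can be maintained explicitly in $\Ot(N^2)$ expected total time, not counting promotions.
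\end{lemma}

\begin{proof}
Let $D$ be the digraph on $U_P$ that contains the links of $P$ not in any child, and an edge $xy$ whenever $x$ and $y$ lie on the boundary of a common child and $x$ reaches $y$ in it. Then $D$ and $P$ have the same reachability on $U_P$. A deletion in $P$ removes a batch of edges from $D$, and $D$ has $O(N^2)$ edges.

\emph{Components.} We pass each batch, in sorted order, to the data structure of Theorem~\ref{thm:bpw}. A strongly connected component of $D$ splits exactly when one of its deleted edges now joins two different components. We then find the $k$ parts with $O(kN)$ queries, which is $O(N^2)$ in total.

When a component splits, a largest part keeps its name and the others receive new names; ties are broken deterministically. For a name $C$, we also write $C$ for its current vertex set, and $C^0$ for its vertex set when the name was created. A vertex is renamed $O(\log N)$ times, so $\sum_C|C^0|=O(N\log N)$. For every vertex $a$ and name $C$ we maintain the number of edges from $a$ into $C$. This costs $O(1)$ per deleted edge and $O(N)$ per renaming.

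\emph{Peeling.} For every source $s\in U_P$ we maintain a union $S$ of components, initially $U_P$. A \emph{supporter} of $C$ is a vertex of $S\setminus C$ with an edge into $C$. At the start, and after each batch, we repeat the following step, as in~\cite{Ita88}. Among the components in $S$ that do not contain $s$ and have no supporter, remove from $S$ the one with the smallest vertex. No reachable vertex is ever removed. When no step applies, following supporters backwards in the acyclic graph of components leads from any component of $S$ to $s$. So $S$ is then the set of vertices reachable from $s$.

\emph{Designated supporters.} Each component $C\subseteq S$ that does not contain $s$ keeps one designated supporter $a$. We look for another when $a$ leaves $S$ or loses its last edge into $C$. Back pointers detect both events. Call a supporter \emph{outer} if it lies outside $C^0$, and \emph{inner} otherwise. The set of outer supporters only shrinks.

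Give the vertices of $U_P$ uniformly random distinct priorities. While $C$ has an outer supporter, we designate the one of smallest priority. To find it, we store for each $s$ and each node of the children's in-lists the smallest priority of an element of $S$ in that node. Updating these values during a promotion fits in the bound~\eqref{eq:cost}. Links never join different components, so every supporter lies in the in-row of some $b\in C$ in the child containing $b$. We temporarily hide $C^0$ from the stored minima. For each $b\in C$ we list the runs of its in-row, promote this row if it has more than $\lambda$ runs, and take the minimum over its runs. Apart from promotions, the search costs $\Ot(|C^0|)$.

The successive states of $D$ and $S$ do not depend on the priorities. The minimum of a fixed shrinking set changes $O(\log N)$ times in expectation, so this bounds the number of searches for the pair $(s,C)$.

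Once no outer supporter remains, we scan $C^0\setminus C$ in the order in which its vertices left $C$, stopping at the first supporter and resuming from there when necessary. A vertex that has left $C$ and is not a supporter never becomes one. Hence the scan costs $O(|C^0|)$ in total. Altogether, each source costs $\Ot(\sum_C|C^0|)=\Ot(N)$ in expectation.
\end{proof}

All answers are determined by the input. An adversary who sees them learns nothing about the random choices, so in the analysis we may regard the sequence of operations as fixed.

\subsection{Answering queries}

Fix copies of the query vertices, again called $u$ and $v$. Let $P_0\subseteq P_1\subseteq\cdots$ be the pieces containing $u$, and let $X_i$ be the out-row of $u$ in $P_i$. A path from $u$ to $\bnd P_i$ inside $P_i$ must visit $\bnd P_{i-1}$ before it uses any edge outside $P_{i-1}$. Therefore
\begin{equation}\label{eq:step}
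X_i=\{y\in\bnd P_i:\text{ some }x\in X_{i-1}\text{ reaches }y\text{ in }P_i\}.
\end{equation}
During the query we record some of the gaps of each $X_i$ in the out-list of $P_i$. An element outside the recorded gaps is a \emph{candidate}. Every element of $X_i$ is a candidate. We compute $X_0$ directly and record all its gaps. For the other levels we use two mutually recursive procedures.

\begin{itemize}
\item $\Find(i,J)$ returns the first element of $X_i$ in an interval $J$ of the list, if there is one. For $i>0$, it uses the counters of $P_i$ to find the first $y\in J$ that is reached in $P_i$ by a candidate $x$ of level $i-1$. If there is no such $y$, it returns nothing. If $\Test(i-1,x)$ succeeds, it returns $y$. Otherwise it starts over. A symmetric version returns the last element.
\item $\Test(i,x)$ succeeds if $\Find(i,\{x\})$ returns $x$. Otherwise it calls $\Find$ on the two sides of $x$ to locate the nearest elements of $X_i$, records the gap between them, and fails.
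\end{itemize}
Both are correct by~\eqref{eq:step}. We treat the in-rows of $v$ symmetrically.

If $u$ and $v$ lie in the same leaf, we first search that leaf. Next, for each non-leaf piece $P$ containing both, let $Q_u$ and $Q_v$ be the children containing them; these may coincide. Using the counters of $P$, we look for a candidate $x\in\bnd Q_u$ for $u$ and a candidate $y\in\bnd Q_v$ for $v$ such that $x$ reaches $y$ in $P$. If there is no such pair, we go on to the next piece. Otherwise we test $x$ and $y$. If both tests succeed, we answer yes, and if not, we look again. When all pieces are exhausted, we answer no.

A positive answer is clearly correct. Conversely, take a path from $u$ to $v$ and the lowest piece $P$ containing it. If $P$ is not a leaf, the path uses a link of $P$ that is in no child. Its first such link starts in the out-row of $u$ in $Q_u$, and its last one ends in the in-row of $v$ in $Q_v$. These two vertices remain candidates, so the answer is yes.

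\paragraph{Cost of an attempt.}
We abort as soon as some row has more than $\lambda+1$ recorded gaps. Every failed test records a new gap, so there are $O(\lambda\log n)$ failed tests. Join each call of $\Find$ to the call made by its successful test, if it has one. This partitions the calls into chains of length $O(\log n)$. Each chain is started by a failed test or by a test of the main loop, so there are $O(\lambda\log n)$ chains.

The candidates of one level form $O(\lambda)$ intervals. Hence one iteration of $\Find$ inspects $O(\lambda\log^2n)$ counters, and there are $O(\lambda\log^2n)$ iterations. One iteration of the main loop inspects $O(\lambda^2\log^2n)$ counters, and there are $O(\lambda\log n)$ of those. An attempt thus takes $O(\lambda^3\log^3n)=O(\log^{15}n)$ time.

\paragraph{Aborted attempts.}
Suppose that a row of $u$ caused the abort; the case of $v$ is symmetric. This row has more than $\lambda$ runs. We compute $X_0,X_1,\dots$ explicitly by~\eqref{eq:step}, until we reach the first $X_i$ with more than $\lambda$ runs. We promote it, discard all recorded gaps, and restart the query. Since $X_{j-1}$ has at most $\lambda$ runs for $j\le i$, the counters give $X_j$ in $\Ot(|\bnd P_j|)$ time. So the aborted attempt and this computation together cost $\Ot(M_{P_i})$, where $M_P$ is the largest boundary size of $P$ and its descendants. We charge this to the promotion.

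\subsection{Bounding the total time}

By Lemmas~\ref{lem:pieces}(c) and~\ref{lem:closure}, maintaining the reachability relations and their counters takes $\Ot(n)$ expected time. By Lemma~\ref{lem:promotions} and~\eqref{eq:cost}, the promotions and the work charged to them cost
\[ \Ot(n^\eps)\cdot\sum_P|\bnd P|\,\big(|U_P|+|U_{P'}|+M_P\big). \]
The boundaries of the children of $P'$ partition $U_{P'}$. Also $\sum_PM_P^2\le O(\log n)\sum_P|\bnd P|^2$, because a piece has $O(\log n)$ ancestors. Hence the sum is $\Ot(n)$. Each query has exactly one attempt that is not aborted. This proves Theorem~\ref{thm:near}.

\section{Decremental reachability in minor-free digraphs}\label{sec:minor}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute the decomposition of Theorem~\ref{thm:gmst}. Assign each vertex and each edge to a node whose bag contains it. For a subtree $T$, let $G_T$ consist of the vertices in the bags of $T$ and the edges assigned to nodes of $T$. We recurse on the decomposition tree by centroids.

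Let $t$ be the centroid of the current subtree $T$. Each component $T'$ of $T-t$ has an adhesion set $A$ of size $O(1)$, which is the intersection of $V(G_{T'})$ with the bag of $t$. We maintain reachability in $G_{T'}$ from and to every vertex of $A$, using Theorem~\ref{thm:bpw}. The recursion has depth $O(\log n)$, so these data structures cost $\Ot(n)$ in total.

Define a digraph $G_t$ on the bag of $t$. It has an edge $xy$ if this is a current edge assigned to $t$, or if $x$ reaches $y$ in some $G_{T'}$ whose adhesion set contains both. This digraph is decremental and lies within the torso. It has the same reachability on the bag as $G_T$. We maintain reachability in $G_t$ from and to each apex by Theorem~\ref{thm:bpw}, and we apply Theorem~\ref{thm:near} to $G_t$ without its apices. A query in $G_t$ then takes $O(1)$ queries to these data structures. The torsos have total size $O(n)$, so the total cost apart from queries is $\Ot(n^{1+\eps})$ for every fixed $\eps>0$.

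Consider a query $(u,v)$ in $G_T$, with both vertices assigned to nodes of $T$. Suppose that a path from $u$ to $v$ meets the bag of $t$. If $u$ is assigned to $t$, its first vertex in the bag is $u$. If $u$ is assigned to a component $T'$, that first vertex is one of the $O(1)$ adhesion vertices that $u$ reaches in $G_{T'}$. The last vertex in the bag is described symmetrically. So $O(1)$ queries in $G_t$ detect all such paths. A path that avoids the bag lies in a single $G_{T'}$, with $u$ and $v$ both assigned to $T'$, and in that case we recurse. A query in $G$ therefore makes $O(\log n)$ queries to the oracles of Theorem~\ref{thm:near}.
\end{proof}

\section{Tameness of reachable sets}\label{sec:tame}

We prove Theorem~\ref{thm:tame}. Write $H_0$ for the base of $H$, and call the vertices of its vortices \emph{vortex vertices}.

\begin{observation}\label{obs:cut}
Let $\Gamma$ be an undirected path in $H_0$ between targets $y<y'$. A connected subgraph of $H$ disjoint from $\Gamma$ cannot contain both a target before $y$ and a target between $y$ and $y'$.
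\end{observation}
\begin{proof}
The path cuts the complement of $\Delta_0$ into two sides. The interior of each vortex disc lies on one side, so no vortex connects the two sides without using a vertex of $\Gamma$.
\end{proof}

By Ramsey's theorem, choose $\rho$ so that every coloring of the pairs of a $\rho$-element set with $2w+2$ colors has a homogeneous subset of size $5w+6$. Choose $K$ sufficiently large in terms of $\rho$ and $p$, and put $\kappa=\max(\rho,K)$.

Suppose that the sequence is not $\kappa$-tame. After renumbering, there are intervals $I_1<\dots<I_K$, each of which meets $X_b\setminus X_a$ for all $1\le a<b\le\rho$. Let $R_a$ be the set of all vertices reachable from $s_a$ in $H_a$. Since the graphs shrink,
\begin{equation}\label{eq:closed}
\text{no edge of $H_b$ leaves $R_a$ when $a\le b$.}
\end{equation}
So, for $a<b$, a path of $H_b$ that ends outside $R_a$ avoids $R_a$ entirely. In particular $R_b\setminus R_a$ is connected, and it contains a target of every $I_c$.

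\paragraph{Step 1: disjoint legs.}
For each even $c$, take a path in $H_\rho$ from $s_\rho$ to a target of $I_c$ outside $R_{\rho-1}$. Its \emph{leg} is the suffix starting at its last vortex vertex, or the whole path if it has no vortex vertex. Legs are directed paths of $H_0$ that avoid $R_{\rho-1}$. The set $R_{\rho-1}$ is connected and meets every $I_c$. If the legs for $c<c'$ intersected, Observation~\ref{obs:cut} would be violated by its targets in $I_1$ and $I_{c+1}$. So the legs are disjoint. At most one of them starts at $s_\rho$, and hence many start on the same vortex disc $\Delta$. (If there is no vortex, we already have a contradiction.)

List the legs starting on $\Delta$ as $\ell_1,\ell_2,\dots$, in the order of their targets. Their first vertices, which we call \emph{feet}, appear around $\Delta$ in the corresponding cyclic order. Let the \emph{fence} $F_i$ consist of the vertices of $\ell_i$ and the bag of its foot.

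For $i<j$, the \emph{sector} $S_{ij}$ is the region bounded by $\ell_i$, $\ell_j$, the arc of $\bnd\Delta_0$ from the target of $\ell_i$ to that of $\ell_j$, and the corresponding arc of $\bnd\Delta$. A vertex not in $F_i\cup F_j$ is \emph{inside} $S_{ij}$ if it is drawn there, or belongs to a bag on that arc of $\bnd\Delta$, or belongs to a vortex whose disc lies in $S_{ij}$. Since the bags containing a vertex are consecutive, every neighbor of an inside vertex is inside or in $F_i\cup F_j$. For the same reason, the insides of nested sectors are nested, and the insides of non-overlapping sectors are disjoint.

As $K$ is large, there are four consecutive legs, renamed $\ell_1,\dots,\ell_4$, such that $S_{14}$ contains no other vortex disc and has none of $s_1,\dots,s_\rho$ inside.

\paragraph{Step 2: disjoint paths to one leg.}
The sector $S_{23}$ contains a whole interval $I_c$ with $c$ odd. For $a<b$, a path from $s_b$ to $I_c$ within $R_b\setminus R_a$ must therefore meet $F_2\cup F_3$. Choose a vertex where it does. Color the pair $(a,b)$ by this vertex if it lies in one of the two bags, and by its leg otherwise. Take a homogeneous set $Z$ of size $5w+6$.

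For $a<b<b'$, the pairs $(a,b)$ and $(b,b')$ cannot be colored by the same vertex, since it would be both in and outside $R_b$. So the color is a leg. By symmetry, assume that it is $\ell_2$.

The leg $\ell_2$ is a path of $H_\rho$. By~\eqref{eq:closed}, each $R_a$ meets it in a suffix, and by homogeneity these suffixes grow strictly with $a\in Z$. For $b\in Z$ other than the smallest element, let $\Pi_b$ be a path in $H_b$ from $s_b$ to the first vertex of its suffix. This path lies in $R_b$ and avoids $R_a$ for every smaller $a\in Z$. Hence the paths $\Pi_b$ are pairwise disjoint.

\paragraph{Step 3: one of the paths avoids the vortex.}
Discard $\Pi_\rho$ if it is present, and discard the at most $3w$ paths that meet the bags of the feet of $\ell_1,\ell_2,\ell_3$. At least $2w+4$ paths remain. Each starts at a vertex not inside $S_{13}$ and ends inside it. Let $\Gamma_b$ be the part of $\Pi_b$ from its last vertex on $\ell_1\cup\ell_3$ to its next vertex on $\ell_2$. This part joins the two legs of $S_{12}$ or of $S_{23}$, and its inner vertices are inside that sector. At least $w+2$ of these parts cross the same sector $S$. Call its legs $\ell$ and $\ell'$.

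We claim that at most $w+1$ of them contain a vortex vertex. Among those that do, take the one whose end on $\ell$ is farthest from the foot. Follow it from that end to its first vortex vertex $z$, which lies on $\bnd\Delta$. This segment, together with parts of $\ell$ and of $\bnd\Delta$, cuts off the corner of $S$ at the foot of $\ell$. Each of the other paths with a vortex vertex, followed from $\ell$, enters this corner and must leave it to reach $\ell'$. It avoids the segment and the bag of the foot, and it does not return to $\ell$. So it meets the bag of $z$. The paths are disjoint, and the claim follows.

Consequently some $\Gamma_a$ with $a<\rho$ is a path of $H_0$ between $\ell$ and $\ell'$. It lies in $R_a$. By~\eqref{eq:closed}, so do the suffixes of the two legs that start at its ends. Together they form a path of $H_0$ between targets of two different even-numbered intervals. The connected set $R_\rho\setminus R_a$ avoids this path and meets every $I_c$. This contradicts Observation~\ref{obs:cut} and proves Theorem~\ref{thm:tame}.

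\section{Counting runs}\label{sec:runs}

We prove Theorem~\ref{thm:runs}. Fix a $\kappa$-tame sequence, where we may assume $\kappa\ge2$, and call its members rows. Given a collection of rows, the \emph{pattern} of an element is the subcollection of rows that contain it. We first bound the number of patterns in windows of consecutive rows, and then deduce the bound on runs.

\subsection{Simultaneous changes are rare}

Given disjoint intervals $I_1,\dots,I_C$, a \emph{$k$-hit} is a set of $k$ rows whose traces on $I_c$ are pairwise distinct for every $c$. Two hits are \emph{separated} if all rows of one precede all rows of the other.

\begin{lemma}\label{lem:hits}
For every $\eta\in(0,1]$ there are $k$ and $C$, depending only on $\kappa$ and $\eta$, such that any $C$ disjoint intervals of size at most $M$ have $O(M^{1+\eta})$ pairwise separated $k$-hits.
\end{lemma}

\begin{proof}
Set
\[ Q=2^{\lceil4(1+\log\kappa)/\eta\rceil},\quad \gamma=\frac{\eta}{4Q^\kappa},\quad \pi=\frac{\gamma^\kappa}{2\cdot\kappa!},\quad k=\lceil\kappa^2/\pi\rceil,\quad C=\lceil\kappa/\pi\rceil. \]
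Suppose that there are $Q(M+1)^{1+\eta}$ separated hits. As $(1+\eta)(1-\eta/2)\ge1$, we can keep exactly $Q^T$ of them, where $(1-\eta/2)T\log Q\ge\log(M+1)$. Label them chronologically by the strings of $[Q]^T$ in lexicographic order.

Choose uniformly at random $t\in[T]$, a string $u\in[Q]^{t-1}$, and a $\kappa$-element set $J\subseteq[Q]$. Independently for each $j\in J$, choose a uniformly random hit whose label starts with $uj$, and a uniformly random row of that hit. This gives $\kappa$ rows in chronological order. Call $I_c$ \emph{good} if their traces on $I_c$ are pairwise distinct and have non-decreasing sizes. In that case no later trace is contained in an earlier one. We show that each $I_c$ is good with probability at least $\pi$. Then some outcome has at least $C\pi\ge\kappa$ good intervals, which contradicts tameness.

Fix $c$. Let $W$ be a uniformly random label, and let $Z\in\{0,\dots,M\}$ be the size of the trace on $I_c$ of a uniformly random row of that hit. Writing $\mathsf H$ for entropy, the chain rule gives
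\begin{equation}\label{eq:entropy}
\sum_{t=1}^T\mathsf H(W_t\mid W_{<t},Z)=\mathsf H(W\mid Z)\ge T\log Q-\log(M+1)\ge\tfrac\eta2\,T\log Q.
\end{equation}
For a prefix $u$, let $\mu_j$ be the distribution of $Z$ given that $W$ starts with $uj$. Let $\theta_u(z)$ be the $\kappa$-th largest of $\mu_1(z),\dots,\mu_Q(z)$, and put $\theta_u=\sum_z\theta_u(z)$. Given $W_{<t}=u$, the digit $W_t$ is one of the $\kappa-1$ most likely digits for $Z$, except with probability at most $\theta_u$. Thus
\[ \mathsf H(W_t\mid W_{<t}=u,Z)\le1+\log\kappa+\theta_u\log Q. \]
Averaging over $t$ and $u$, and using~\eqref{eq:entropy} and the choice of $Q$, we obtain $\E[\theta_u]\ge\eta/4$.

Let $\beta=\sum_z\min_{j\in J}\mu_j(z)$. For each $z$, one of the at most $Q^\kappa$ choices of $J$ attains $\theta_u(z)$ as this minimum. Hence $\E[\beta]\ge\gamma$. Given $u$ and $J$, the distributions $\mu_j$ for $j\in J$ have a common part of mass $\beta$. With probability $\beta^\kappa$ all $\kappa$ sizes are drawn from this part. They are then independent and identically distributed, so they are non-decreasing with probability at least $1/\kappa!$. By convexity, the sizes are non-decreasing with probability at least $\gamma^\kappa/\kappa!=2\pi$.

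Finally, the $k$ traces within a hit are distinct. So two of the chosen traces coincide with probability at most $\binom\kappa2/k\le\pi$.
\end{proof}

\subsection{Patterns in windows}

In the next lemma the rows need not be tame.

\begin{lemma}\label{lem:nohit}
Fix $k$ and $C'$. If $\ell\ge1$ rows contain no $k$-hit for any $C'$ disjoint intervals, then they have $O(\ell\log(\ell+1))$ distinct patterns.
\end{lemma}

\begin{proof}
Keep one element of each pattern. Cut the kept elements, in order, into blocks of size $4^k$, ignoring a remainder. A row is \emph{new} on a set if its trace there differs from the traces of all earlier rows. At least $2k$ rows are new on each block, since $r$ distinct traces give at most $2^r$ patterns. For each block in turn, write down $k$ rows that are new on it and were not written for the previous block. The resulting sequence is $k$-sparse.

Suppose that it contains a $(k,2C')$-formation. A block contributes only $k$ entries, so the first, third, fifth and subsequent odd-numbered permutations occupy disjoint ranges of blocks. These ranges span $C'$ disjoint intervals. On each interval all $k$ rows of the formation are new, so they form a $k$-hit. Hence there is no such formation, and Theorem~\ref{thm:klazar} bounds the number of blocks by $O(\ell\log(\ell+1))$.
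\end{proof}

\begin{lemma}\label{lem:windows}
Consider disjoint windows of consecutive rows of a $\kappa$-tame sequence of length $m$. The numbers of distinct patterns in the windows sum to $O\big((m+N^{1+\eps})\log(m+1)\big)$.
\end{lemma}

\begin{proof}
Take $k$ and $C$ from Lemma~\ref{lem:hits} with $\eta=\eps/2$, and put $B=\lceil N^{\eta/(4C+1)}\rceil$. Split $\Omega$ recursively into at most $B$ intervals of nearly equal size, down to single elements. The resulting tree has constant depth $d$. A \emph{key} of a node $\nu$ is a set of $C$ disjoint intervals, each a union of children of $\nu$. A node has at most $B^{2C}$ keys.

For a window, let $e_\nu$ be the sum, over the keys of $\nu$, of the maximum number of separated $k$-hits for that key within the window. Put $E=\sum_\nu e_\nu$. Hits in different windows are separated. So by Lemma~\ref{lem:hits}, the values of $E$ sum over all windows to
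\begin{equation}\label{eq:E}
O\Big(B^{2C}\sum_\nu|\nu|^{1+\eta}\Big)=O\big(B^{2C}N^{1+\eta}\big).
\end{equation}

Fix a window with $\ell$ rows. Let $\ell_\nu$ be the number of their distinct traces on $\nu$. This is the number of rows that are new on $\nu$ within the window. We claim that
\begin{equation}\label{eq:children}
\sum_{\nu'\text{ child of }\nu}\ell_{\nu'}\le C\ell_\nu+kB\,(B^{2C}+e_\nu).
\end{equation}
A row that is new on a child is new on $\nu$. So the rows that are new on fewer than $C$ children contribute at most $C\ell_\nu$. Assign to every other row the key formed by the first $C$ children on which it is new. Any $k$ rows with the same key form a hit. Grouping them consecutively shows that there are at most $k(B^{2C}+e_\nu)$ such rows. Each contributes at most $B$, which proves~\eqref{eq:children}.

\emph{Mark} every node $\nu$ with $e_\nu>0$, and all its ancestors. At most $(d+1)E$ nodes are marked, and the maximal unmarked nodes partition $\Omega$. Apply~\eqref{eq:children} to the marked nodes from the top down. Since $C$ and $d$ are constants, the values $\ell_\nu$ of the maximal unmarked nodes sum to $O(\ell+B^{2C+1}E)$.

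We next check that Lemma~\ref{lem:nohit} applies inside an unmarked node, with $C'=(3C)^d+1$. We show by induction on $i$ that if a node of height at most $i$ contains more than $(3C)^i$ disjoint nonempty intervals, then it or a descendant has a key in which every member contains one of these intervals. For $i=0$ this is vacuous. For $i>0$ there are three cases.
\begin{itemize}[nosep]
\item At least $2C$ intervals meet more than one child. Take every second one and round it outwards to a union of children. The results are disjoint and give a key.
\item At least $C$ children each contain an interval. These children give a key.
\item Otherwise, some child contains more than $((3C)^i-2C)/C\ge(3C)^{i-1}$ intervals, and we apply induction.
\end{itemize}
Enlarging an interval keeps distinct traces distinct. So a $k$-hit for $C'$ intervals inside a node would cause that node to be marked.

By Lemma~\ref{lem:nohit}, applied to one row per trace, an unmarked node $\nu$ has $O(\ell_\nu\log(m+1))$ patterns. The window therefore has $O((\ell+B^{2C+1}E)\log(m+1))$ patterns. Summing over the windows with~\eqref{eq:E} completes the proof, since $B^{4C+1}N^{1+\eta}=O(N^{1+\eps})$.
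\end{proof}

\subsection{From patterns to runs}

\begin{proof}[Proof of Theorem~\ref{thm:runs}]
Give each element a coordinate $0$, its position in the initial list, and coordinates $j\ge1$ that record its membership in $X_j$. Just before $X_j$ is promoted, the list is sorted lexicographically by the coordinates $j-1,j-2,\dots,0$. A \emph{break} at step $j$ is a pair of neighbors in the list of which exactly one is in $X_j$. The number of runs exceeds the number of breaks by at most one.

For a break at step $j$, let $i<j$ be the largest coordinate below $j$ on which its two elements differ. Charge the break to the number $\mu\in(i,j]$ divisible by the highest power of two, say $2^s$. The window $[\mu-2^s,\mu+2^s)$ contains both $i$ and $j$.

Fix $\mu$. The \emph{type} of an element is the tuple of its coordinates in this window. Let $r$ be the number of types. At a step $j\ge\mu$ of the window, group the elements into \emph{classes} by the coordinates $\mu,\dots,j-1$. Divide each class into \emph{cells} by the coordinates $\mu-2^s,\dots,\mu-1$. Classes and cells are contiguous in the list, and they are unions of types. A break charged to $\mu$ lies between two neighboring cells of one class.

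The set $X_j$ splits this class into two classes of the next step, with $r_1$ and $r_2$ types. Each such break has an element of the first new class at one end of a cell, and that class meets at most $r_1$ cells. The same holds for the second. So the class has at most $2\min(r_1,r_2)$ breaks charged to $\mu$. A type lies on the smaller side of a split at most $\log r$ times. Hence at most $2r\log N$ breaks are charged to $\mu$ altogether.

For a fixed $s$ the windows are disjoint. One of them contains coordinate $0$ and has at most $N$ types. In the others, types are patterns, and Lemma~\ref{lem:windows} applies. Summing over the $O(\log(m+1))$ values of $s$ proves the theorem.
\end{proof}

\appendix
\section{Construction of the pieces}\label{app}

We prove Lemma~\ref{lem:pieces}, using two known facts about simple triangulations with $f$ triangles.
\begin{itemize}
\item On a fixed surface other than the sphere, there is a non-contractible simple cycle of length $O(\sqrt f)$~\cite{AH78,CHM15}. A non-contractible cycle at most twice as long as the shortest one can be found in $\Ot(f)$ time~\cite{CCL12}.
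\item On the sphere, let vertices and triangles have nonnegative weights of total $1$, with no triangle heavier than $2/3$. In linear time one can find a simple cycle of length $O(\sqrt f)$ with weight at most $2/3$ strictly on each side~\cite{Mil86}.
\end{itemize}
Alternating the weights to keep the number of holes bounded is standard; see~\cite{KMS13}.

\paragraph{The graph $\Ghat$.}
Extend the drawing of the base to a simple triangulation of the surface with $O(n)$ triangles. In it, each vortex disc is a cone with a new center $o$, with \emph{spokes} $oz_j$ and \emph{rim edges} $z_jz_{j+1}$. To achieve this we may subdivide each edge of $G$ a constant number of times and add isolated vertices to $G$. A new vertex on a rim receives the bag of its predecessor, together with itself. Edges added only to complete the triangulation are not edges of $G$.

Each triangle carries its own small graph, called its \emph{atom}. For a triangle outside the vortex discs, the atom has copies of the three corners. For the triangle $oz_jz_{j+1}$, it has copies of $B_j\cup B_{j+1}$. Place each base edge in one adjacent atom, and each vortex edge in one atom of its vortex that contains both ends.

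Across a spoke $oz_j$, link the two copies of every vertex of $B_j$. Across any other edge of the triangulation, link the two copies of each of its endpoints. The atoms and links form $\Ghat$. All copies of a vertex are connected by links, which gives~(a).

\paragraph{The tree.}
The root is $\Ghat$. While some component of the surface is not a sphere, cut it along a non-contractible cycle of length $O(\sqrt n)$, and cap each new boundary with a cone of dummy triangles. This takes $O(1)$ cuts. A simple cycle uses at most two edges at the center of a cone, so in the end the dummy triangles form $O(1)$ edge-connected sets.

A \emph{region} is an edge-connected set of original triangles in a triangulated sphere. Its \emph{holes} are the edge-connected components of the remaining triangles. A hole and its complement are both edge-connected, so each hole is a disc bounded by a simple cycle. The piece of a region consists of its atoms and the links across the edges that two of its triangles share in this sphere. The children of the root are the pieces of the maximal regions. Each of these has $O(1)$ holes.

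A region with one triangle is a leaf. To split a larger region, replace each hole by a cone and find a separating cycle. At even depths, or if there are no holes, spread the weight evenly over the triangles of the region. Otherwise spread it over the centers of the cones. The children are the edge-connected components of the region's triangles on the two sides of the cycle.

The depth is $O(\log n)$, and the construction takes $\Ot(n)$ time. Each hole of a child contains either the opposite side of the cycle or a cone whose center is strictly on the child's side. Thus the number of holes grows by at most one in a step, and in a step that weights the centers it goes from $r$ to at most $2r/3+1$. It therefore stays $O(1)$. Property~(b) is immediate.

\paragraph{Boundary sizes.}
For a non-leaf piece $A$, let $c_A$ be the number of edges along which it was cut. Then $c_A^2$ is at most a constant times its number of triangles, so $\sum_Ac_A^2=O(n\log n)$. For $P$ equal to $A$ or a descendant of $A$, let $a(A,P)$ count the incidences between these edges and the triangles of $P$. Then $|U_P|=O(1+\sum_Aa(A,P))$, where the sum has $O(\log n)$ terms. For a fixed $A$, the values $a(A,P)$ over the pieces of one depth sum to at most $2c_A$. By the Cauchy--Schwarz inequality,
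\[ \sum_P|U_P|^2=O(n\log n)+O(\log^2n)\sum_Ac_A^2=O(n\log^3n), \]
which is~(c).

\paragraph{Tameness.}
The root has no boundary, so let $P$ be another piece. Contract the links of $P$ that join two atoms outside the vortex discs. This does not change reachability, and it turns those atoms into a plane graph.

The triangles of $P$ in the vortex discs form \emph{fans}, the maximal sets connected across spokes. There are $O(1)$ fans, because the centers have $O(1)$ copies after the root's cuts and each hole passes through a copy at most once. Draw each fan as a slightly smaller disc. On its boundary place, in order, the two copies of rim endpoints from each of its atoms. The bag of both copies is that atom together with the next atom of the fan, if there is one. This makes the fan a vortex of width at most $4w$. The links across rim edges are drawn in the base without crossings. So the contracted piece is near-embedded in the sphere.

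Only $O(1)$ vertices of $\bnd P$ come from spokes on the boundary of the region. Each of the others is a copy of an endpoint of an edge bounding some hole, and we assign it to one such hole. For a fixed hole, give each of its vertices a new pendant out-neighbor drawn inside the hole. These new vertices are targets. By Theorem~\ref{thm:tame}, the traces of chronological out-rows on this hole form a tame sequence.

Order $\bnd P$ by concatenating the orders of the $O(1)$ holes and appending the $O(1)$ remaining vertices. Among any disjoint intervals of this order, all but $O(1)$ lie within single holes. So out-rows are $\kappa$-tame for a larger constant $\kappa$. Reversing all edges gives the same for in-rows. This proves~(d).

\begin{thebibliography}{BCLW19}
\small
\bibitem[AH78]{AH78} M.~O. Albertson and J.~P. Hutchinson. On the independence ratio of a graph. \emph{J. Graph Theory}, 1978.
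\bibitem[BCLW19]{BCLW19} O.~Ben-Eliezer, C.~Canonne, S.~Letzter, and E.~Waingarten. Finding monotone patterns in sublinear time. FOCS 2019.
\bibitem[BPW19]{BPW19} A.~Bernstein, M.~Probst, and C.~Wulff-Nilsen. Decremental strongly-connected components and single-source reachability in near-linear time. STOC 2019.
\bibitem[CCL12]{CCL12} S.~Cabello, \'E.~Colin de Verdi\`ere, and F.~Lazarus. Algorithms for the edge-width of an embedded graph. \emph{Comput. Geom.}, 2012.
\bibitem[CHM15]{CHM15} \'E.~Colin de Verdi\`ere, A.~Hubard, and A.~de Mesmay. Discrete systolic inequalities and decompositions of triangulated surfaces. \emph{Discrete Comput. Geom.}, 2015.
\bibitem[DHV22]{DHV22} G.~Ducoffe, M.~Habib, and L.~Viennot. Diameter, eccentricities and distance oracle computations on $H$-minor free graphs and graphs of bounded (distance) Vapnik--Chervonenkis dimension. \emph{SIAM J. Comput.}, 2022.
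\bibitem[DS07]{DS07} K.~Diks and P.~Sankowski. Dynamic plane transitive closure. ESA 2007.
\bibitem[Dur14]{Dur14} R.~Durbin. Efficient haplotype matching and storage using the positional Burrows--Wheeler transform (PBWT). \emph{Bioinformatics}, 2014.
\bibitem[FSW25]{FSW25} J.~Fox, B.~Sudakov, and Y.~Wigderson. Color-avoiding directed paths in tournaments. arXiv:2512.10438.
\bibitem[GL21]{GL21} W.~T. Gowers and J.~Long. The length of an $s$-increasing sequence of $r$-tuples. \emph{Combin. Probab. Comput.}, 2021.
\bibitem[HJ26]{HJ26} M.~Hajiaghayi and M.~JafariRaviz. Graph minor decomposition in almost-linear time. arXiv:2612.02453.
\bibitem[HKNS15]{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
\bibitem[IK\L S17]{IKLS17} G.~F. Italiano, A.~Karczmarz, J.~\L\k{a}cki, and P.~Sankowski. Decremental single-source reachability in planar digraphs. STOC 2017.
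\bibitem[Ita88]{Ita88} G.~F. Italiano. Finding paths and deleting edges in directed acyclic graphs. \emph{Inf. Process. Lett.}, 1988.
\bibitem[Kar18]{Kar18} A.~Karczmarz. Decremental transitive closure and shortest paths for planar digraphs and beyond. SODA 2018.
\bibitem[KK20]{KK20} D.~Kempa and T.~Kociumaka. Resolution of the Burrows--Wheeler transform conjecture. FOCS 2020.
\bibitem[Kla92]{Kla92} M.~Klazar. A general upper bound in extremal theory of sequences. \emph{Comment. Math. Univ. Carolin.}, 1992.
\bibitem[KMS13]{KMS13} P.~N. Klein, S.~Mozes, and C.~Sommer. Structured recursive separator decompositions for planar graphs in linear time. STOC 2013.
\bibitem[KPPS25]{KPPS25} K.~Kluk, M.~Pilipczuk, M.~Pilipczuk, and G.~Stamoulis. Faster diameter computation in graphs of bounded Euler genus. arXiv:2502.07501.
\bibitem[KW26]{KW26} A.~Karczmarz and M.~W{\l}odarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473.
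\bibitem[KZ25]{KZ25} A.~Karczmarz and D.~W. Zheng. Subquadratic algorithms in minor-free digraphs: (weighted) distance oracles, decremental reachability, and more. SODA 2025.
\bibitem[\L\k{a}c13]{Lac13} J.~\L\k{a}cki. Improved deterministic algorithms for decremental reachability and strongly connected components. \emph{ACM Trans. Algorithms}, 2013.
\bibitem[Mil86]{Mil86} G.~L. Miller. Finding small simple cycle separators for 2-connected planar graphs. \emph{J. Comput. Syst. Sci.}, 1986.
\bibitem[Niv10]{Niv10} G.~Nivasch. Improved bounds and new techniques for Davenport--Schinzel sequences and their generalizations. \emph{J. ACM}, 2010.
\bibitem[NNRR14]{NNRR14} H.~Q. Ngo, D.~T. Nguyen, C.~R\'e, and A.~Rudra. Beyond worst-case analysis for joins with Minesweeper. PODS 2014.
\bibitem[RS03]{RS03} N.~Robertson and P.~D. Seymour. Graph minors. XVI. Excluding a non-planar graph. \emph{J. Combin. Theory Ser. B}, 2003.
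\bibitem[RZ08]{RZ08} L.~Roditty and U.~Zwick. Improved dynamic reachability algorithms for directed graphs. \emph{SIAM J. Comput.}, 2008.
\bibitem[Sub93]{Sub93} S.~Subramanian. A fully dynamic data structure for reachability in planar digraphs. ESA 1993.
\bibitem[Tho04]{Tho04} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J. ACM}, 2004.
\end{thebibliography}

\end{document}
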